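# The Iwasawa μ-invariant vanishes for a positive proportion of tame twists

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $E/\mathbb Q$ be an elliptic curve of conductor $N$, and let $p\nmid N$ be an odd prime such that $E[p]$ is irreducible. If $E$ is supersingular at $p$ we require $a_p=0$, which is automatic for $p\ge5$. Fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\overline{\mathbb Q}_p$.

Let $\theta$ be an even Dirichlet character of conductor prime to $Np$, and put $\mathcal O=\mathbb Z_p[\theta]$. In the ordinary case, the twist of $E$ by $\theta$ has a $p$-adic L-function $\mathscr L(E,\theta,T)\in\mathcal O[[T]]$ over the cyclotomic $\mathbb Z_p$-extension $\mathbb Q_\infty$, normalized by the real Néron period [MTT86], [GV00, §3]. In the supersingular case it has two signed L-functions [Pol03]; we fix a sign and use the same notation. Write $\mu(E,\theta)$ for the $\mu$-invariant of this series. For imprimitive $\theta$ this means the invariant of the associated primitive character.

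Conjectures of Greenberg [Gre99, Conjecture 1.11] and Pollack [Pol03, Conjecture 6.3], extended to twists, predict the following.

**Conjecture (1.1)** *One has $\mu(E,\theta)=0$ for every $\theta$.*

This is the analogue of the Ferrero–Washington theorem [FW79]. Vanishing of $\mu$ is also the hypothesis under which Greenberg and Vatsal transport the main conjecture along a congruence [GV00, Theorem 1.4]. The known results are of three kinds.

**A.** *Special primes.* For trivial $\theta$, He and Yan [HY26] prove the conjecture at $p=3$, and also treat $p=2$. Geng and Zhai [GZ26] prove it when $p$ is large in terms of $E$. Paşol and Ţurcaş [PT26] extend the latter result to certain twists, with $p$ large in terms of the twist. For reducible $E[p]$, which we do not consider, see [GV00] and the preprint [LY26].

**B.** *An unspecified branch.* Following work of Sun and of Kim and Sun, He and Yan prove a generation theorem for modular symbols with denominator $p^n$ [HY26, Theorem 1.4]. Such a theorem shows that the $p$-adic measure on $\mathbb Z_p^\times$ is nonzero modulo $p$. It follows that $\mu$ vanishes after twisting by *some* power of the Teichmüller character. For $p\ge5$ it does not say which power, and so it says nothing about $\mu(E,\theta)$. To isolate a branch, [HY26] assumes a joint surjectivity conjecture.

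**C.** *Unit L-values.* One can force $\mu=0$ by making a single L-value a unit. This goes back to Ash and Stevens [AS86]. Lee and Sun [LS19] obtain residual nonvanishing for $\gg X$ of the roughly $X^2$ characters of modulus at most $X$.

We do not prove Conjecture (1.1) for an individual twist. We prove that for every $E$ and every $p$ as above it holds, on the trivial branch, for a positive proportion of twists unramified at $p$. Write $\varphi$ for Euler's function and $\sigma$ for the sum of divisors.

**Theorem (1.2)** *There is a finite set $\mathcal D$ of primes not dividing $Np$, depending only on $N$ and $p$, with the following property. Let $\Psi$ be the finite set of Dirichlet characters whose conductor is $1$ or lies in $\mathcal D$. Let $M$ be squarefree and prime to $Np$ and to $\mathcal D$, and suppose $p\nmid\varphi(M)$. Then for at least*
$$\frac{\varphi(M)}{4(p-1)^2}-\bigl(\sigma(M)-\varphi(M)\bigr)$$
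*characters $\chi$ modulo $M$, there is $\psi\in\Psi$ such that $\chi\psi$ is even and $\mu(E,\chi\psi)=0$.*

For prime $M$ the bound is $(M-1)/4(p-1)^2-2$. Let $M_0$ be the product of the primes in $\mathcal D$. Then Conjecture (1.1) holds for a positive proportion of the characters modulo $M_0M$, for *every* large prime $M\not\equiv1\pmod p$. Summing over $M$ gives the next result.

**Corollary (1.3)** *The number of even primitive $\theta$, of conductor at most $X$ and prime to $Np$, with $\mu(E,\theta)=0$ is*
$$\gg_{E,p}\ X^2/(\log X)^{1/(p-1)}.$$

**Corollary (1.4)** *Assume that $E$ is ordinary at $p$ and that its $p$-adic Galois representation is surjective. For each character $\theta=\chi\psi$ supplied by Theorem (1.2), the Selmer group of $E[p^\infty]\otimes\mathcal O(\theta)$ over $\mathbb Q_\infty$ is cofinitely generated over $\mathbb Z_p$.*

Here is the idea of the proof. Put $\Delta=\mu_{p-1}\subset\mathbb Z_p^\times$. If $\mu>0$, then the $\Delta$-conjugates of a certain measure sum to zero modulo $p$, and the problem is to separate the summands. For Dirichlet L-functions, Sinnott [Sin84] does this by using the rationality of the Fourier transform of the measure. Modular symbols have no such property.

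What they do have is additivity. The measure attached to the path between two cusps is a difference of two measures, one depending on each endpoint. We take $2p-2$ cusps $p$-adically close to $0$ and $2p-2$ cusps close to $\infty$, and join every cusp of the first kind to every cusp of the second. Theorem (2.1) says that the $\Delta$-sums cannot vanish along all of these paths unless the measures themselves are trivial.

That theorem concerns arbitrary functions on $(\mathbb Z/p^n)^\times$. Its proof produces two recurrences, one from the upper and one from the lower unipotent subgroup, and separates the conjugates by taking their commutator. The commutator step is modelled on the involutivity of characteristic varieties [Gab81].

In Section 3 we apply this to the Hecke translates of level $M$ of the modular symbol of $E$. If nearly all twists had $\mu>0$, then each path would impose only a few linear conditions on the space of translates. The number of paths does not grow with $M$, so a large subspace would satisfy all the conditions at once, contrary to Theorem (2.1). The primes in $\mathcal D$ are the determinants of the paths. These cannot all be $1$, which is why the method needs the auxiliary twist $\psi$ and does not reach $E$ itself.

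## 2 A noncommutative analogue of Sinnott's lemma

Let $\mathbb F=\overline{\mathbb F}_p$ and $s=p-1$. An isometry $g$ of $\mathbb Z_p^\times$ acts on functions on $(\mathbb Z/p^n)^\times$ by $(gF)(z)=F(g^{-1}z)$. For $x,y\in p\mathbb Z_p$ we have the isometry
$$t_{x,y}(z)=\frac{z-x}{1-yz},$$
which sends $x$ to $0$ and $1/y$ to $\infty$. Put $(\operatorname{Tr}F)(z)=\sum_{\eta\in\Delta}F(\eta z)$.

**Theorem (2.1)** *For $0\le i,j<2s$, let $x_i,y_j\in\mathbb Z_p$ satisfy $x_i\equiv ip^3$ and $y_j\equiv jp^3\pmod{p^9}$. Let $n\ge7$, and let $F_i,G_j:(\mathbb Z/p^n)^\times\to\mathbb F$ be functions such that*
$$\operatorname{Tr}\bigl(t_{x_i,y_j}(F_i-G_j)\bigr)$$
*is a constant function for every $i$ and $j$. Then each $F_i-G_j$ factors through $(\mathbb Z/p^7)^\times$.*

Let $\mathcal M$ be the space of $\mathbb F$-valued functions on $(1+p\mathbb Z_p)/(1+p^n\mathbb Z_p)$, and put $e=p^{n-1}$. The map
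$$\nu\longmapsto\sum_{w\bmod e}\nu(1+pw)(1+T)^w$$
identifies $\mathcal M$ with $\mathbb F[T]/(T^e)$. The constant functions form $T^{e-1}\mathcal M$.

An operator $X$ on $\mathcal M$ has *order at least $a$* if $XT^k\mathcal M\subset T^{k+a}\mathcal M$ for all $k\ge 0$. It has *exact order $a$* if $X-cT^a$ has order at least $a+1$ for some $c\in\mathbb F^\times$. Exact orders add under composition. If $X$ has exact order $a$, then
$$X\nu\in T^k\mathcal M,\quad a\le k\le e\quad\Longrightarrow\quad \nu\in T^{k-a}\mathcal M.\tag{1}$$

**Lemma (2.2)** *Let $g\in GL_2(\mathbb Z_p)$ be congruent to $1$ modulo $p^m$, where $m\ge2$. Put $d=p^{m-1}$ and $c(g)=(g(1)-1)/p^m\bmod p$. Then $g-1-c(g)T^d$ has order at least $d+1$.*

*Proof.* Write $g(z)=z+p^m\rho(z)$, where $\rho:\mathbb Z_p\to\mathbb Z_p$ is $1$-Lipschitz. In the coordinate $w$, the map $g$ is $w\mapsto w+d\rho(1+pw)$. Since $(1+T)^d=1+T^d$, we get
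$$g\nu=\sum_{0\le j<e/d}T^{dj}(\rho_j\nu),\qquad \rho_j(w)=\binom{\rho(1+pw)}{j}\bmod p,$$
where $\rho_j\nu$ is the pointwise product. We have $\rho_0=1$ and $\rho_1=c(g)$.

Suppose $j\ge2$ and $p^a\le j<p^{a+1}$. By Lucas' theorem, $\rho_j$ has period $p^a$. Multiplication by $\rho_j$ therefore commutes with $T^{p^a}$, and so lowers the $T$-adic order by at most $p^a-1\le j-1$. Hence the $j$-th term has order at least $dj-j+1$, which exceeds $d$. ∎

*Proof of Theorem (2.1).* Put $d_1=p^2$ and $d_2=p^5$. Consider the transformations
$$u(x):z\mapsto z-x,\qquad v(y):z\mapsto \frac{z}{1-yz},\qquad h(c):z\mapsto(1+c)z.$$
For $x,y\in p^3\mathbb Z_p$, multiplying matrices gives
$$t_{x,y}\equiv h(xy)\,v(y)\,u(x)\equiv h(-xy)\,u(x)\,v(y)\tag{2}$$
modulo $p^9$ and up to scalars. By Lemma (2.2), transformations that are congruent in this sense differ on $\mathcal M$ by an operator of order at least $p^8\ge2d_2$.

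For $\eta\in\Delta$ put $U_\eta=u(p^3/\eta)$ and $V_\eta=v(\eta p^3)$, and put $H=h(2p^6)$. Lemma (2.2) and (2) give the following facts.

1. For $\eta\ne\zeta$, the operators $U_\eta-U_\zeta$ and $V_\eta-V_\zeta$ have exact order $d_1$.
2. The operator $H-1$ has exact order $d_2$.
3. Modulo operators of order at least $2d_2$, the operator $H$ commutes with every $U_\zeta$ and $V_\eta$, and
$$U_\zeta V_\eta-V_\eta U_\zeta\equiv(\eta/\zeta)(H-1)V_\eta U_\zeta .$$

The $U_\zeta$ commute with one another, as do the $V_\eta$.

Subtracting $G_0$ from all the functions, we may assume $G_0=0$. Define $F_{i,\eta},G_{j,\eta}\in\mathcal M$ by $F_{i,\eta}(z)=F_i(\eta z)$ and $G_{j,\eta}(z)=G_j(\eta z)$. Let $k\le e$ be maximal such that all of these lie in $T^k\mathcal M$.

If $k\ge e-2d_2$, then they are all killed by $T^{p^6}$. They are then invariant under $w\mapsto w+p^6$, which is the assertion. So we suppose that
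$$k+2d_2\le e-1$$
and derive a contradiction.

*Two recurrences.* We have $t_{x,y}(\eta z)=\eta\,t_{x/\eta,\eta y}(z)$. The hypothesis therefore says that
$$\sum_\eta t_{x_i/\eta,\,\eta y_j}(F_{i,\eta}-G_{j,\eta})\in T^{e-1}\mathcal M.$$
Put $F'_{i,\eta}=U_\eta^iF_{i,\eta}$ and $G'_{j,\eta}=V_\eta^jG_{j,\eta}$. Apply the first factorization in (2) to the $F$-terms and the second to the $G$-terms. This gives
$$Y_{ij}:=\sum_\zeta U_\zeta^i\,G'_{j,\zeta}\ \equiv\ H^{ij}\sum_\eta V_\eta^j\,F'_{i,\eta}\pmod{T^{k+2d_2}\mathcal M}.\tag{3}$$

Extend $Y$ by zero to an array indexed by $\mathbb Z^2$. Let $U_\zeta$, $V_\eta$ and $H$ act on arrays entry by entry, and define
$$(SY)_{ij}=Y_{i+1,j},\qquad (RY)_{ij}=H^{-i}Y_{i,j+1}.$$
Fix an ordering of $\Delta$ and put
$$P=\prod_\zeta(S-U_\zeta),\qquad Q=\prod_\eta(R-V_\eta).$$
Let $P_\zeta$ and $Q_\eta$ be the same products with the indicated factor omitted.

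The operator $S-U_\zeta$ kills the $\zeta$-term on the left of (3). The operator $R-V_\eta$ kills the $\eta$-term on the right modulo $T^{k+2d_2}\mathcal M$. The factors of $P$ commute, and those of $Q$ commute modulo order $2d_2$. Hence
$$\begin{aligned}(PY)_{ij}&=0&&(0\le i<s,\ 0\le j<2s),\\ (QY)_{ij}&\in T^{k+2d_2}\mathcal M&&(0\le i<2s,\ 0\le j<s).\end{aligned}\tag{4}$$

*Their commutator.* From $SR=H^{-1}RS$ and fact 3 we obtain
$$[S-U_\zeta,\,R-V_\eta]\equiv(H-1)\bigl((\eta/\zeta)V_\eta U_\zeta-RS\bigr)$$
modulo order $2d_2$. Any two of our operators commute modulo order $d_2$. The Leibniz rule therefore gives
$$[P,Q]\equiv(H-1)J,\qquad J=\sum_{\zeta,\eta}P_\zeta Q_\eta\bigl((\eta/\zeta)U_\zeta V_\eta-SR\bigr),$$
again modulo order $2d_2$. By (4), the entries of $[P,Q]Y$ with $0\le i,j<s$ lie in $T^{k+2d_2}\mathcal M$. Cancelling $H-1$ by (1), we obtain a third recurrence:
$$(JY)_{ij}\in T^{k+d_2}\mathcal M\qquad(0\le i,j<s).\tag{5}$$

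*Elimination.* We now work in $\overline{\mathcal M}=T^k\mathcal M/T^{k+d_2}\mathcal M$. Here $H$ acts trivially, and the $U_\zeta$ and $V_\eta$ generate a commutative $\mathbb F$-algebra $A$. Regard $P$, $Q$ and $J$ as polynomials in $A[S,R]$.

On polynomials of degree less than $2s$ in each variable, define an $A$-linear map $\lambda$ to $\overline{\mathcal M}$ by $\lambda(S^iR^j)=Y_{ij}$. By (4), $\lambda$ kills the multiples of $P$ and of $Q$ in its domain. By (5), it kills each $P_\zeta Q_\eta J$.

Put $\alpha_\zeta=P_\zeta(U_\zeta)$ and $\beta_\eta=Q_\eta(V_\eta)$. Divide $J$ by $S-U_\zeta$ and then by $R-V_\eta$. The remainder is
$$J(U_\zeta,V_\eta)=(\eta/\zeta-1)\,\alpha_\zeta\beta_\eta U_\zeta V_\eta,$$
and this element must kill $\lambda(P_\zeta Q_\eta)$. Therefore
$$\alpha_\zeta\beta_\eta\,\lambda(P_\zeta Q_\eta)=0\qquad(\zeta\ne\eta).\tag{6}$$

Let
$$\delta=\prod_{\zeta<\eta}(U_\zeta-U_\eta)(V_\zeta-V_\eta).$$
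As a polynomial in the $U$'s and $V$'s, it is divisible by each $\alpha_\zeta\beta_\eta$. Lagrange interpolation modulo $P$ and $Q$ gives
$$\delta Y_{ij}=\sum_{\zeta,\eta}U_\zeta^iV_\eta^jC_{\zeta\eta},\qquad C_{\zeta\eta}=\frac{\delta}{\alpha_\zeta\beta_\eta}\,\lambda(P_\zeta Q_\eta),$$
for $0\le i,j<2s$. By (6), $\delta C_{\zeta\eta}=0$ when $\zeta\neq\eta$. Thus
$$\delta^2Y_{ij}=\sum_\zeta U_\zeta^iV_\zeta^j\,\delta C_{\zeta\zeta}.$$

Since $G_0=0$, we have $Y_{i0}=0$ for all $i$. Applying $P_\zeta$ to the column $j=0$ gives $\alpha_\zeta\delta C_{\zeta\zeta}=0$. It follows that $\delta^3Y_{ij}=0$ for all $i$ and $j$. Finally, (3) gives
$$\alpha_\zeta G'_{j,\zeta}=\lambda(P_\zeta R^j),\qquad \beta_\eta F'_{i,\eta}=\lambda(S^iQ_\eta).$$
So $\delta^4$ carries every $F'_{i,\eta}$ and every $G'_{j,\zeta}$ into $T^{k+d_2}\mathcal M$.

The operator $\delta^4$ has exact order $4(p-1)(p-2)p^2$, which is less than $d_2=p^5$. By (1), all the $F'_{i,\eta}$ and $G'_{j,\zeta}$ lie in $T^{k+1}\mathcal M$. The same then holds for the $F_{i,\eta}$ and $G_{j,\zeta}$. This contradicts the maximality of $k$. ∎

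## 3 Twisted p-adic L-functions

### Modular symbols

Let $f$ be the newform attached to $E$, and let $\Omega_E$ be the real Néron period. For $r\in\mathbb P^1(\mathbb Q)$ put
$$[r]=\frac1{\Omega_E}\operatorname{Re}\Bigl(2\pi i\int_{i\infty}^r f(z)\,dz\Bigr).$$
This function is even and has period $1$. Write $\{x,y\}$ for the divisor $(y)-(x)$. A *symbol* is an additive map $\operatorname{Div}^0\mathbb P^1(\mathbb Q)\to\mathbb F$.

We first note that for every multiple $L$ of $Np$ there is a prime $q$ with
$$q\equiv1\pmod L,\qquad a_q\not\equiv q+1\pmod p.\tag{7}$$
Indeed, $E[p]$ is odd and irreducible, hence absolutely irreducible. Its Galois image is therefore nonabelian and has no nontrivial normal $p$-subgroup. So the commutator subgroup of the image contains an element of trace different from $2$, and Chebotarev's theorem gives (7).

Let $\Gamma(L)$ be the principal congruence subgroup. Let $g_0,\dots,g_q$ represent the left $\Gamma(L)$-orbits of integer matrices of determinant $q$ that are congruent to $1$ modulo $L$. Every cusp $x$ is $\Gamma(L)$-equivalent to each $g_ix$.

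By [GV00, Proposition 3.1 and Remark 3.4], the numbers $[\gamma\infty]$ with $\gamma\in\Gamma_1(N)$ generate $\mathbb Z_{(p)}$. The Hecke relation shows that $(a_q-q-1)[r]$ is a sum of such numbers. So every $[r]$ is $p$-integral, and
$$\xi_E(\{x,y\})=[y]-[x]\bmod p$$
is a nonzero $\Gamma_0(N)$-invariant symbol. Let $\mathcal V$ be the $\mathbb F$-span of the symbols $\xi_E\circ g$ for $g\in GL_2^+(\mathbb Q)$. Each element of $\mathcal V$ is invariant under some congruence subgroup.

The following is a standard form of Ihara's lemma.

**Lemma (3.1)** *Let $\xi\in\mathcal V$. Each of the following conditions implies $\xi=0$.*

1. *$\xi(\{\infty,\gamma\infty\})=0$ for all $\gamma$ in some congruence subgroup.*
2. *For some prime $\ell$, the symbol $\xi$ is invariant under translation by a nonzero ideal of $\mathbb Z[1/\ell]$.*
3. *For some prime $\ell$, the symbol $\xi$ is invariant under $z\mapsto\ell^2z$.*

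*Proof.* For the first condition, take $L$ sufficiently divisible, and take $q$ and $g_i$ as above. For each of the finitely many $g$ occurring in $\xi$, the matrices $gg_ig^{-1}$ represent the Hecke operator $T_q$ on $\Gamma_0(N)$. Hence $\sum_i\xi\circ g_i=a_q\xi$. By hypothesis, $\xi(\{x,y\})$ depends only on the $\Gamma(L)$-classes of $x$ and $y$. The same sum therefore equals $(q+1)\xi$, and (7) gives $\xi=0$.

For the second condition, let $G$ be the stabilizer of $\xi$ in $SL_2(\mathbb Q)$. The map $\gamma\mapsto\xi(\{\infty,\gamma\infty\})$ is a homomorphism on $G$, and it kills every element that fixes a cusp. The group $G$ contains the given translations, and also their conjugates by an element that moves $\infty$. After conjugation by a rational translation, $G$ therefore contains the upper and lower unipotent matrices with entries in some nonzero ideal of $\mathbb Z[1/\ell]$. By Vaserstein's theorem [Vas72], [Lie81], these generate a group containing a principal congruence subgroup of $SL_2(\mathbb Z[1/\ell])$. So the first condition holds.

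The third condition implies the second, because $\xi$ is invariant under some nonzero integer translation. ∎

### Mazur–Tate elements

Let $\theta$ be a character modulo a squarefree integer $L$ prime to $Np$, and let $\bar p$ be an inverse of $p$ modulo $L$. For $a\in(\mathbb Z/p^n)^\times$ put
$$S_n(\theta)(a)=\sum_{b\in(\mathbb Z/L)^\times}\theta^{-1}(b)\Bigl[\frac{\bar p^{\,n}b}{L}-\frac a{p^n}\Bigr],$$
reduced to $\mathbb F$. Up to a unit and a relabelling, the values of $\operatorname{Tr}S_n(\theta)$ are the coefficients of the reduced Mazur–Tate element at the $(n-1)$-st layer of $\mathbb Q_\infty$.

We fix a parity, and call $n$ *admissible* if it has that parity. In the supersingular case we take the parity that belongs to the chosen sign. In the ordinary case either parity will do. Call $\theta$ *degenerate* if $\operatorname{Tr}S_n(\theta)$ is constant for all large admissible $n$.

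**Lemma (3.2)** *If $\theta$ is odd, or if $\theta$ is even and $\mu(E,\theta)>0$, then $\theta$ is degenerate.*

*Proof.* If $\theta$ is odd, then $S_n(\theta)$ is an odd function and its trace is zero.

Suppose that $\theta$ is even and primitive, with $\mu(E,\theta)>0$. In the ordinary case, let $\alpha$ be the unit root of $X^2-a_pX+p$. The measure that defines $\mathscr L(E,\theta,T)$ has reduction $\alpha^{-n}\bigl(S_n(\theta)-\alpha^{-1}S_{n-1}(\theta)\bigr)$ at level $n$ [MTT86]. Thus
$$\operatorname{Tr}S_n(\theta)=\alpha^{-1}\operatorname{Tr}S_{n-1}(\theta)\qquad(n\ge2).$$
Since $\operatorname{Tr}S_1(\theta)$ is constant, so is every $\operatorname{Tr}S_n(\theta)$.

In the supersingular case, the Mazur–Tate elements of admissible level are integral multiples of the images of $\mathscr L(E,\theta,T)$. See [Pol03, Proposition 6.18], and [PT26, (7)] for forms with character. So $\operatorname{Tr}S_n(\theta)=0$ for admissible $n$.

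Now suppose that $\theta$ is induced from a character $\theta'$ modulo $L/\ell$. The Hecke relation
$$\sum_{j=1}^{\ell-1}[y+j/\ell]=a_\ell[\ell y]-[\ell^2y]-[y]$$
expresses $S_n(\theta)$ as a linear combination of multiplicative translates of $S_n(\theta')$. So degeneracy passes from $\theta'$ to $\theta$. ∎

### Hecke translates

A *disc of depth $n$* is a set $B=a+p^n\mathbb Z_p$ with $a\in\mathbb Z$ and $n\ge0$. Put $\beta_B(z)=(z-a)/p^n$. For a divisor $D$ of degree zero, define
$$m(D,B)=\xi_E(\beta_BD).$$
Suppose that $g\in GL_2^+(\mathbb Z[1/p])$ has lower left entry divisible by $N$, and that $gB$ is again a disc. Then $\beta_{gB}\,g\,\beta_B^{-1}$ preserves $\mathbb Z_p$, so it is a scalar multiple of an element of $\Gamma_0(N)$. Hence $m(gD,gB)=m(D,B)$.

Let $M$ be squarefree and prime to $Np$, and put $\Gamma=\Gamma_0(Np)$. Let $\mathcal H$ be the set of integer matrices of determinant $M$ with lower left entry divisible by $Np$. These act on $\mathbb Z_p$ by isometries. Put
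$$W=\mathbb F[\Gamma\backslash\mathcal H]\cong\bigotimes_{\ell\mid M}\mathbb F[\mathbb P^1(\mathbb F_\ell)].$$
This space has dimension $\sigma(M)$. The group $\Gamma$ acts on it on the right, through its surjection onto $\prod_{\ell\mid M}SL_2(\mathbb F_\ell)$.

For $w=\sum w_hh\in W$ put
$$m_w(D,B)=\sum_hw_h\,m(hD,hB).$$
Each $m_w(\cdot,B)$ lies in $\mathcal V$. If $g\in GL_2^+(\mathbb Z[1/p])$ is congruent to $1$ modulo $NM$, and $B$ and $gB$ are discs, then
$$m_w(gD,gB)=m_w(D,B).\tag{8}$$
Let $W_0$ be the set of $w$ such that $m_w(\cdot,B)=0$ for all discs $B$ of sufficiently large admissible depth. It is a $\Gamma$-submodule of $W$.

**Proposition (3.3)** *The codimension of $W_0$ in $W$ is at least $\varphi(M)$.*

*Proof.* Consider the vector
$$w_*=\sum_{d\mid M}(-1)^{\omega(d)}\operatorname{diag}(d,M/d),$$
where $\omega(d)$ is the number of prime factors of $d$. It is a tensor product of vectors of degree zero, where the degree of a vector is the sum of its coefficients. Up to sign, the symbol $m_{w_*}(\cdot,p^n\mathbb Z_p)$ is obtained from $\xi_E\circ p^{-n}$ by applying the operators $\xi\mapsto\xi\circ\ell-\xi\circ\ell^{-1}$ for $\ell\mid M$. Here a rational number stands for the corresponding dilation. These operators are injective on $\mathcal V$ by Lemma (3.1). Thus $w_*\notin W_0$.

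For a nontrivial character $\tau:\mathbb F_\ell\to\mathbb F^\times$, put $w_\tau=\sum_{b\in\mathbb F_\ell}\tau(b)\,(b)$. We claim that $w_\tau$ generates the degree zero submodule of $\mathbb F[\mathbb P^1(\mathbb F_\ell)]$. Apply $z\mapsto-1/z$ and average over translations. This shows that the submodule generated by $w_\tau$ contains
$$(\infty)-\ell^{-1}\sum_{b\in\mathbb F_\ell}(b).$$
If $p\nmid\ell+1$, the differences of the conjugates of this vector span the degree zero submodule. If $p\mid\ell+1$, it is the constant vector. In that case the degree zero submodule modulo constants is simple, because $p$ is odd [Mor80]. The claim follows in both cases.

Every vector $\bigotimes_\ell w_{\tau_\ell}$ therefore generates a submodule containing $w_*$, and so lies outside $W_0$. These $\varphi(M)$ vectors are eigenvectors for the translations, with distinct characters. Their images in $W/W_0$ are therefore linearly independent. ∎

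The next proposition is of the same type as the generation theorem mentioned in **B**. We give a direct proof of the form that we need.

**Proposition (3.4)** *Let $w\in W$. Suppose that, for all large admissible $n$, the function $a\mapsto m_w(\{\infty,0\},a+p^n\mathbb Z_p)$ on $(\mathbb Z/p^n)^\times$ factors through $(\mathbb Z/p^7)^\times$. Then $w\in W_0$.*

*Proof.* We evaluate $m_w$ only on discs of admissible depth. Call a divisor $D$ *regular* at $z\in\mathbb Z_p$ if, for the discs $B$ in some neighbourhood of $z$, the value $m_w(D,B)$ depends only on the depth of $B$.

Let $r\in\mathbb Q\cap\mathbb Z_p^\times$. We first show that $\{\infty,r\}$ is regular on $\mathbb Z_p\smallsetminus\{r\}$. Let $h_1$ be the transformation fixing $r$ and $\infty$, and $h_2$ the transformation fixing $r$ and $0$, each with derivative $p^k$ at $r$. Each has a matrix $1+(p^k-1)\pi$, where $\pi$ is a rational idempotent independent of $k$. So (8) applies to both when $k$ is even and sufficiently divisible.

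Choose a small disc $\Omega$ around $r$, and put
$$f_1(B)=m_w(\{\infty,r\},B),\qquad f_2(B)=m_w(\{0,r\},B).$$
For $B\subset\Omega$ of depth $n$, we have $f_i(h_iB)=f_i(B)$. By hypothesis, $f_1(B)-f_2(B)$ is a function $\kappa(n)$ of $n$ alone. The transformation $u=h_1^{-1}h_2$ is an isometry of $\Omega$, and
$$f_1(uB)=f_1(h_2B)=f_2(B)+\kappa(n+k)=f_1(B)+\kappa(n+k)-\kappa(n).$$
Since $\mathbb F$ has characteristic $p$, it follows that $f_1(u^pB)=f_1(B)$.

In the coordinate $1/(z-r)$, the map $u$ is a nontrivial translation. So the $u^p$-orbit of any $z\in\Omega\smallsetminus\{r\}$ is dense in a neighbourhood of $z$. This proves regularity on $\Omega\smallsetminus\{r\}$. A power of $h_1$ moves $\mathbb Z_p$ into $\Omega$, which gives regularity on $\mathbb Z_p\smallsetminus\{r\}$.

For $\gamma\in\Gamma(NMp)$, the divisor
$$\{\infty,\gamma\infty\}=\{\infty,\gamma r\}-\gamma\{\infty,r\}$$
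is thus regular away from $\gamma r$. Using two values of $r$, we see that it is regular on all of $\mathbb Z_p$.

Now $\mathbb Z_p$ is compact and $\Gamma(NMp)$ is finitely generated. So there is $c\ge1$ with the following property for each $\gamma$ in a generating set: for $n\ge c$, the value $m_w(\{\infty,\gamma\infty\},a+p^n\mathbb Z_p)$ depends only on $n$ and on $a\bmod p^c$. By the cocycle relation, the property holds for all $\gamma\in\Gamma(NMp)$. Part 1 of Lemma (3.1) now gives
$$m_w(\cdot,B)=m_w(\cdot,B')$$
whenever $B$ and $B'$ have the same depth $n\ge c$ and are congruent modulo $p^c$.

Consequently $\xi_n=m_w(\cdot,p^n\mathbb Z_p)$ is invariant under translation by $NMp^c\mathbb Z$ for every admissible $n\ge c$. If $k$ is even and $p^k\equiv1\pmod{NM}$, then (8) gives $\xi_n=\xi_{n+k}\circ p^k$. So $\xi_n$ is invariant under translation by $NM\mathbb Z[1/p]$, and it vanishes by part 2 of Lemma (3.1). The translations by $NM\mathbb Z$ permute the discs of depth $n$ transitively. Hence $w\in W_0$. ∎

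### Proof of Theorem (1.2)

We begin by choosing the cusps. Put $x_i=ip^3$ for $0\le i<2s$, and put $(c_0,d_0)=(0,1)$. For each $j$ with $1\le j<2s$, we choose integers $c_j<0<d_j$ with
$$N\mid c_j,\qquad c_j\equiv-jp^3\pmod{p^9},\qquad d_j\equiv-1\pmod{p^9},$$
such that the $2s$ numbers $A_{ij}=d_j-x_ic_j$ are all primes exceeding $N$.

Such a choice exists by the theorem of Green, Tao and Ziegler [GT10], [GT12], [GTZ12]. It states that finitely many integral affine forms, with pairwise non-proportional linear parts, are simultaneously prime infinitely often, provided that there is no local obstruction and that the linear parts are simultaneously positive somewhere. The first and last conditions are clear here. At $p$, all our forms are congruent to $-1$. Modulo any other prime we may take $c_j\equiv0$ and $d_j\equiv1$.

Let $\mathcal D$ be the set of these primes $A_{ij}$, and put $A_{i0}=1$. Since $A_{ij}\equiv-1\pmod p$ for $j\ge1$, we have $p\nmid\varphi(A_{ij})$ in all cases. Also $c_j$ and $d_j$ are coprime, and $y_j=c_j/d_j$ is congruent to $jp^3$ modulo $p^9$.

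Let $M$ be as in the theorem, and let $\mathcal G$ be the set of characters $\chi$ that the theorem counts. For $w\in W$ and each $n$, define functions on $(\mathbb Z/p^n)^\times$ by
$$F_i(a)=m_w(\{\infty,x_i\},a+p^n\mathbb Z_p),\qquad G_j(a)=m_w(\{\infty,d_j/c_j\},a+p^n\mathbb Z_p).$$
Let $K_{ij}$ be the subspace of those $w\in W$ for which $\operatorname{Tr}\bigl(t_{x_i,y_j}(F_i-G_j)\bigr)$ is constant for all large admissible $n$. We have $G_0=0$, and $F_0$ is the function in Proposition (3.4). That proposition and Theorem (2.1) therefore give
$$\bigcap_{i,j}K_{ij}\subset W_0.\tag{9}$$

We next show that
$$\dim K_{ij}\ge\varphi(M)-\#\mathcal G.\tag{10}$$
Fix $i$ and $j$, and drop them from the notation for $x,y,c,d,A$. The matrix $g=\begin{pmatrix}d&x\\c&1\end{pmatrix}$ has determinant $A$. It carries $\{\infty,0\}$ to $\{d/c,x\}$, and $t_{x,y}^{-1}(z)=g(z/d)$.

Let $b$ run over the $\varphi(M)$ classes in $(\mathbb Z/AM)^\times$ with $bc\equiv1\pmod A$, and put
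$$h_b=\begin{pmatrix}1&b\\0&AM\end{pmatrix}g^{-1}=\begin{pmatrix}(1-bc)/A&(bd-x)/A\\-cM&dM\end{pmatrix}.$$
These matrices lie in $\mathcal H$ and represent distinct classes of $\Gamma\backslash\mathcal H$. They satisfy
$$h_b\{d/c,x\}=\Bigl\{\infty,\frac b{AM}\Bigr\},\qquad h_b\,t_{x,y}^{-1}(z)=\frac b{AM}+\frac z{dAM}.$$
Put $a'=a/(dAM)\in(\mathbb Z/p^n)^\times$, and let $\bar p$ be an inverse of $p$ modulo $AM$. For $w=h_b$, the definition of $m$ gives
$$\bigl(t_{x,y}(F_i-G_j)\bigr)(a)=\Bigl[\frac{\bar p^{\,n}b}{AM}-\frac{a'}{p^n}\Bigr]\bmod p.$$

For a character $\chi$ modulo $M$, put $w_\chi=\sum_b\chi^{-1}(b)h_b$. These vectors are linearly independent, because $p\nmid\varphi(M)$. Since $p\nmid\varphi(A)$, we can detect the congruence $bc\equiv1\pmod A$ with characters. For $w=w_\chi$ this gives
$$\bigl(t_{x,y}(F_i-G_j)\bigr)(a)=\frac1{\varphi(A)}\sum_{\psi\bmod A}\psi^{-1}(c)\,S_n(\chi\psi)(a').$$
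If $\chi\notin\mathcal G$, then every $\chi\psi$ on the right is degenerate by Lemma (3.2). Hence $w_\chi\in K_{ij}$, and (10) follows.

There are $4(p-1)^2$ pairs $(i,j)$. Proposition (3.3), (9) and (10) now give
$$\varphi(M)\le\operatorname{codim}W_0\le\sum_{i,j}\operatorname{codim}K_{ij}\le4(p-1)^2\bigl(\sigma(M)-\varphi(M)+\#\mathcal G\bigr).$$
This is the required inequality. ∎

### Consequences

*Proof of Corollary (1.3).* Suppose that $M$ is as in Theorem (1.2) and that $\sum_{\ell\mid M}1/\ell\le\epsilon$. Then $\sigma(M)-\varphi(M)$ and the number of imprimitive characters modulo $M$ are both $O(\epsilon\,\varphi(M))$. For $\epsilon$ small in terms of $p$, the theorem therefore gives $\gg_pM$ *primitive* characters $\chi$. Distinct primitive characters $\chi$ give distinct characters $\chi\psi$, each of conductor at most $M\max\mathcal D$.

Fix $z$ larger than $Np$ and than every prime in $\mathcal D$. Consider the squarefree $M\le Y$ all of whose prime factors exceed $z$ and are not congruent to $1$ modulo $p$. By the Landau–Selberg–Delange theorem, their number is asymptotic to $C_zY/(\log Y)^{1/(p-1)}$ for some $C_z>0$. The mean of $\sum_{\ell\mid M}1/\ell$ over these $M$ has upper limit at most $\sum_{\ell>z}\ell^{-2}$. So if $z$ is large, at least half of them satisfy the bound $\epsilon$. Summing over these, with $Y=X/\max\mathcal D$, proves the corollary. ∎

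*Proof of Corollary (1.4).* The field cut out by $\theta$ is unramified at the primes dividing $Np$, so it is linearly disjoint from $\mathbb Q(E[p^\infty])$. Hence the image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_{p^\infty}))$ on $T_pE\otimes\mathcal O(\theta)$ contains $SL_2(\mathbb Z_p)$.

Under this hypothesis, Kato proves that the dual Selmer group is torsion over $\mathcal O[[T]]$ and that its characteristic ideal divides the $p$-adic L-function integrally [Kat04, Theorem 17.4]. For this lattice, his period agrees with $\Omega_E$ up to a $p$-adic unit, because the Gauss sum of $\theta$ is a unit. The functional equation gives $\mu(E,\theta^{-1})=\mu(E,\theta)$, so the convention used for twisting does not matter. The characteristic ideal therefore has $\mu$-invariant zero, which is the assertion. ∎
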